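\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{known}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rp}{\mathbb{R}^+}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ve}{\varepsilon}
\begin{document}

\title{\Large\bf A short proof of Gallagher's theorem on every fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize
Let $\psi$ be a monotonic function with $\sum\psi(n)\log n=\infty$. Beresnevich, Haynes and Velani proved that if $\alpha\in\R$ and $\psi$ satisfy a certain Diophantine condition, then for almost every $\beta$ the inequality
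$$
\|n\alpha\|\,\|n\beta\|<\psi(n)
$$
has infinitely many solutions $n\in\N$. We give a short, self-contained proof, which also shows that the Diophantine condition can be dropped. The idea is to use only those $n$ with $\|n\alpha\|^2\le\psi(n)$. For such $n$ the overlap estimate follows from a $2\times2$ determinant, and the pigeonhole principle shows that there are enough of them. The same argument gives the divergence part of Gallagher's theorem on every line in $\R^k$ parallel to a coordinate axis.
\end{abstract}

\part{\Large Background and main results}

\section*{Notation}

We write $\|x\|$ for the distance between a real number $x$ and $\Z$, and $\Rp$ for the set of positive reals. The Lebesgue measure of a subset $X$ of the circle $\T:=\R/\Z$ is $|X|$. The letter $p$ always denotes a prime. An integer vector is \emph{primitive} if the greatest common divisor of its coordinates is $1$. Both $a\ll b$ and $b\gg a$ mean that $a\le Cb$ for some constant $C>0$.

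\section{Multiplicative approximation on fibers}

\subsection{Background}

Let $k\ge2$ and let $\psi:\N\to\Rp$ be a monotonic function such that
\begin{equation}\label{divk}
\sum_{n=1}^\infty\psi(n)(\log n)^{k-1}=\infty\,.
\end{equation}
Gallagher \cite{G62} showed in 1962 that for almost every $(\alpha_1,\dots,\alpha_k)\in\R^k$ one has $\|n\alpha_1\|\cdots\|n\alpha_k\|<\psi(n)$ for infinitely many $n\in\N$. Thus a typical point of the plane satisfies Littlewood's conjecture with two logarithms to spare. A line is a null set, however, so this gives no information about a prescribed fiber $\{\alpha\}\times\R$. The first divergence theorem for fibers is the following \cite[Theorem~2.1]{BHV}.

\begin{known}[Beresnevich, Haynes \& Velani]
Let $\alpha\in\R$ have continued fraction denominators $q_\ell$. Suppose that $\psi:\N\to\Rp$ is monotonic, that
\begin{equation}\label{div}
\sum_{n=1}^\infty\psi(n)\log n=\infty\,,
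\end{equation}
and that
\begin{equation}\label{lb}
\liminf_{\ell\to\infty}q_\ell^{3-\ve}\psi(q_\ell)\ge1\qquad\text{for some }\ve>0\,.
\end{equation}
Then, for almost every $\beta\in\R$, the inequality
\begin{equation}\label{ineq}
\|n\alpha\|\,\|n\beta\|<\psi(n)
\end{equation}
has infinitely many solutions $n\in\N$.
\end{known}

The original proof needs sharp upper bounds for the size of the Bohr sets $\{n\le N:\|n\alpha\|<\delta\}$, which are derived from the Ostrowski expansion in \cite[\S\S3--6]{BHV}. These are followed in \cite[\S10]{BHV} by a construction modelled on ubiquity and by overlap estimates in three separate cases.

The simplest proof that we know of in the literature is due to Chow \cite{Chow}. He finds large generalised arithmetic progressions inside Bohr sets, uses the geometry of numbers to average $\varphi(n)/n$ over them (here $\varphi$ is Euler's function), and then applies the Duffin--Schaeffer theorem \cite{DS}. The upper bounds for Bohr sets are quoted from \cite{BHV}. His result allows a shift in the first factor of \eqref{ineq}, and in place of \eqref{lb} it assumes that $\alpha$ is irrational and not Liouville. Chow and Technau extended the method to $\R^k$ \cite{CT19} and to shifts in every factor \cite{CT24}; for related inhomogeneous results see Yu \cite{Yu}. One could now replace the Duffin--Schaeffer theorem by the much deeper theorem of Koukoulopoulos and Maynard \cite{KM}. Even then $\varphi(n)/n$ has to be averaged, since the pointwise lower bound loses a factor of $\log\log n$.

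\subsection{Main results}

Our purpose is to give an elementary proof of the above theorem. Condition \eqref{lb} plays no part in it, and so we obtain a stronger statement.

\begin{theorem}\label{T1}
Let $\alpha$ be any real number and let $\psi:\N\to\Rp$ be a monotonic function satisfying \eqref{div}. Then, for almost every $\beta\in\R$, inequality \eqref{ineq} has infinitely many solutions $n\in\N$.
\end{theorem}

\begin{remark}
The proof uses the pigeonhole principle, the Cauchy--Schwarz inequality and the Lebesgue density theorem. It requires no continued fractions, no upper bound or structure theorem for Bohr sets, no averages of Euler's function and no theorem of Duffin--Schaeffer type.
\end{remark}

\begin{remark}
The simplification comes from the choice of denominators. As in \cite[\S10]{BHV}, we approximate $(\alpha,\beta)$ by points $(r/n,s/n)$ with $(n,r,s)$ primitive. The fractions $s/n$ need not be reduced, so two denominators $m$ and $n$ may share as many as $\gcd(m,n)$ of them. This is the hardest case in \cite{BHV}, where $\|n\alpha\|$ is taken to be roughly $n^{-1/3}$. We require instead that $\|n\alpha\|\le\psi(n)^{1/2}$. With this restriction, $\gcd(m,n)$ divides a small non-zero determinant whenever there is any overlap at all, and the shared fractions need no separate treatment (Lemma~\ref{L4}). The cost of primitivity is controlled by comparing $n$ with $n/p$ (Lemma~\ref{L3}), and this is why no upper bounds for Bohr sets are needed.
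\end{remark}

\begin{remark}
The other ingredients are known. The passage from positive to full measure is the argument behind Cassels' zero-one law \cite{Cassels}. The count of overlapping arcs and the second moment argument go back to Duffin and Schaeffer \cite{DS}. Primitive vectors were used in place of reduced fractions by Gallagher \cite{G65}, and Hauke-Treuer and Ram\'irez \cite{HR} have recently combined them with a truncation of the hyperbolic regions in order to treat non-monotonic $\psi$ in the whole space $\R^k$. An estimate of the form \eqref{det} below occurs in \cite[\S10]{BHV}, where it is used differently. Inequality \eqref{recip} is a truncated form of the bound $\sum_{n\le N}\|n\alpha\|^{-1}\gg N\log N$, for which see \cite{LV} and \cite[Theorem~1.3]{BHV}. Finally, Ram\'irez, Simmons and S\"uess \cite{RSS} used the pigeonhole principle in a similar way to obtain divergent sums on arbitrary fibers in simultaneous approximation.
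\end{remark}

The argument extends to higher dimensions with very little change.

\begin{theorem}\label{T2}
Let $k\ge2$, let $\alpha_1,\dots,\alpha_{k-1}$ be any real numbers and let $\psi:\N\to\Rp$ be a monotonic function satisfying \eqref{divk}. Then, for almost every $\beta\in\R$, the inequality
\begin{equation}\label{ineqk}
\|n\alpha_1\|\cdots\|n\alpha_{k-1}\|\,\|n\beta\|<\psi(n)
\end{equation}
has infinitely many solutions $n\in\N$.
\end{theorem}

\begin{remark}
Chow and Technau \cite[Theorem~1.2]{CT19} proved this when the multiplicative exponent of $(\alpha_1,\dots,\alpha_{k-1})$ is less than $(k-1)/(k-2)$, and thereby solved \cite[Problem~2.1]{BHV}. As far as we know, Theorems~\ref{T1} and~\ref{T2} have not previously been established without a Diophantine hypothesis.
\end{remark}

\begin{remark}
Our proof is specific to the homogeneous problem and does not recover the inhomogeneous results of \cite{Chow,CT19,CT24}. Indeed, it is shown in \cite{CT24} that Theorem~\ref{T1} becomes false for certain Liouville numbers $\alpha$ if $\|n\alpha\|$ is replaced by $\|n\alpha-\gamma\|$ with a suitable $\gamma$.
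\end{remark}

\part{\Large Establishing the main results}

\section{Proof of Theorem \ref{T1}}\label{S2}

\subsection{From positive measure to full measure}

Fix $\alpha\in\R$, and let $\cW(\psi)$ be the set of $\beta\in\T$ for which \eqref{ineq} has infinitely many solutions.

\begin{lemma}\label{L1}
If $\inf_{j\in\N}|\cW(\psi/j)|>0$, then $|\cW(\psi)|=1$.
\end{lemma}

\begin{proof}
The sets $\cW(\psi/j)$ are nested, so their intersection $X$ has positive measure. Since $\|nh\beta\|\le h\|n\beta\|$, we have $hX\subset X$ for every $h\in\N$. Fix a density point of $X$ and let $I_h$ be the open arc of length $1/h$ centred there. Multiplication by $h$ is injective on $I_h$ and expands lengths by a factor of $h$. Hence $|\cW(\psi)|\ge|X|\ge h\,|X\cap I_h|$, and the right hand side tends to $1$ as $h\to\infty$.
\end{proof}

The hypotheses of Theorem~\ref{T1} are unaffected when $\psi$ is divided by a positive constant. It is therefore enough to show that they imply
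\begin{equation}\label{goal}
|\cW(\psi)|\ge\tfrac1{12}\,.
\end{equation}

\subsection{Choosing the denominators and the limsup set}\label{setup}

If $\psi(n)>\frac12\|n\alpha\|$ for infinitely many $n$, then $\cW(\psi)=\T$. This happens if $\alpha$ is rational. It also happens if $\inf\psi>0$, because $\liminf\|n\alpha\|=0$. So we may assume that $\alpha$ is irrational, that $\psi$ is non-increasing and tends to $0$, and that for some $n_0\in\N$
\begin{equation}\label{small}
\Psi(n):=\frac{\psi(n)}{\|n\alpha\|}\le\frac12\qquad\text{for all }n\ge n_0\,.
\end{equation}
We shall use only the denominators in the set
\begin{equation}\label{defN}
\cN:=\big\{n\in\N:\|n\alpha\|\le\Psi(n)\big\}=\big\{n\in\N:\|n\alpha\|^2\le\psi(n)\big\}\,.
\end{equation}
Let $r_n$ be the integer nearest to $n\alpha$. Call $s\in\Z$ \emph{admissible} for $n$ if $(n,r_n,s)$ is primitive; this depends only on $s$ modulo $n$. Define
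$$
E_n:=\bigcup_{\substack{0\le s<n\\ s\text{ admissible for }n}}\Big\{\beta\in\T:\Big\|\beta-\frac sn\Big\|<\frac{\Psi(n)}n\Big\}
\qquad\text{and}\qquad
S(N):=\sum_{n\in\cN,\ n\le N}\Psi(n)\,.
$$
Clearly $|E_n|\le2\Psi(n)$. If $\beta\in E_n$ then $\|n\beta\|<\Psi(n)$, which is \eqref{ineq}. Thus every point lying in infinitely many of the sets $E_n$ belongs to $\cW(\psi)$.

\subsection{The sum of the measures}

We first show that $\cN$ is large enough.

\begin{lemma}\label{L2}
$S(N)\to\infty$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $N\in\N$ and $0<\delta\le1$. A randomly placed arc of length $\delta$ contains on average $(N+1)\delta$ of the points $0,\alpha,\dots,N\alpha\in\T$, so some such arc contains more than $N\delta$ of them. Subtracting the one with the least index from each of the others, we find that
\begin{equation}\label{pigeon}
\#\{1\le n\le N:\|n\alpha\|\le\delta\}>N\delta-1\,.
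\end{equation}
Taking $\delta=j/N$ shows that the $j$th smallest of the numbers $\|\alpha\|,\dots,\|N\alpha\|$ is at most $j/N$. Therefore
\begin{equation}\label{recip}
\sum_{\substack{1\le n\le N\\ \|n\alpha\|\le N^{-3/4}}}\frac1{\|n\alpha\|}\ \ge\sum_{1\le j\le N^{1/4}}\frac Nj\ \ge\ \tfrac14N\log N\,.
\end{equation}
For $0<y<1$, let $N(y)$ be the number of $n$ with $\psi(n)\ge y$. By monotonicity, $n\le N(y)$ if and only if $y\le\psi(n)$. We claim that
\begin{equation}\label{level}
\sum_{n\le N(y)}\log n\ \le\ y^{-2/3}\log(1/y)\ +\ 4\sum_{n\in\cN,\ n\le N(y)}\frac1{\|n\alpha\|}\,.
\end{equation}
If $N(y)\le y^{-2/3}$, the first term on the right suffices. Otherwise, apply \eqref{recip} with $N=N(y)$. Every $n$ occurring there satisfies $\|n\alpha\|^2\le N^{-3/2}\le y\le\psi(n)$ and so lies in $\cN$. This proves the claim. Integrating \eqref{level} over $0<y<1$ gives
$$
\sum_{n=1}^\infty\min\{1,\psi(n)\}\log n\ \le\ 9+4\sum_{n\in\cN}\Psi(n)\,,
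$$
and the left hand side is infinite by \eqref{div}.
\end{proof}

Next we check that the restriction to admissible numerators costs only a constant factor.

\begin{lemma}\label{L3}
For every $N\in\N$,
$$
\sum_{n\in\cN,\ n\le N}|E_n|\ \ge\ S(N)-2S(n_0)\,.
$$
\end{lemma}

\begin{proof}
Each prime $p$ dividing $\gcd(n,r_n)$ excludes $n/p$ residues $s$. For $n\ge n_0$ the arcs making up $E_n$ are disjoint by \eqref{small}, and so
\begin{equation}\label{sieve}
|E_n|\ \ge\ 2\Psi(n)-2\sum_{p\,\mid\,\gcd(n,r_n)}\frac{\Psi(n)}p\,.
\end{equation}
For $n<n_0$ this inequality fails by at most $2\Psi(n)$.

Suppose that $n\in\cN$ and $p\mid\gcd(n,r_n)$, and put $m=n/p$. Then $\|m\alpha\|=|m\alpha-r_n/p|=\|n\alpha\|/p$ and $\psi(m)\ge\psi(n)$. It follows that $m\in\cN$ and $\Psi(n)\le\Psi(m)/p$. Hence, for each fixed $p$,
$$
\sum_{\substack{n\in\cN,\ n\le N\\ p\,\mid\,\gcd(n,r_n)}}\Psi(n)\ \le\ \frac{S(N)}p\,.
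$$
Summing \eqref{sieve} now gives
$$
\sum_{n\in\cN,\ n\le N}|E_n|\ \ge\ 2S(N)\Big(1-\sum_p\frac1{p^2}\Big)-2S(n_0)\,.
$$
It remains to note that $\sum_pp^{-2}\le\frac14+\sum_{j\ge1}\frac1{(2j+1)^2-1}=\frac12$.
\end{proof}

\subsection{The overlap estimate}

The next lemma is the reason for the definition of $\cN$.

\begin{lemma}\label{L4}
If $m,n\in\cN$ are distinct, then $|E_m\cap E_n|\le12\,\Psi(m)\Psi(n)$.
\end{lemma}

\begin{proof}
Put $g:=\gcd(m,n)$ and $\Delta:=m\Psi(n)+n\Psi(m)$. If an arc of $E_n$ meets an arc of $E_m$, then their centres can be written as $s/n$ and $t/m$, where $s$ is admissible for $n$, $t$ is admissible for $m$, and
\begin{equation}\label{pairs}
0\le s<n,\qquad|ms-nt|<\Delta\,.
\end{equation}
We may assume that there is at least one such pair $(s,t)$. Since $m,n\in\cN$, we also have
\begin{equation}\label{det}
|mr_n-nr_m|=|m(r_n-n\alpha)-n(r_m-m\alpha)|\le m\|n\alpha\|+n\|m\alpha\|\le\Delta\,.
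\end{equation}
The vectors $(n,r_n,s)$ and $(m,r_m,t)$ are primitive and $m\ne n$, so
$$
m\,(n,r_n,s)-n\,(m,r_m,t)=(0,\ mr_n-nr_m,\ ms-nt)
$$
is non-zero. Its coordinates are multiples of $g$, and are at most $\Delta$ in absolute value. Therefore
$$
g\le\Delta\,.
$$
Consequently, the multiple $ms-nt$ of $g$ in \eqref{pairs} can take at most $2\Delta/g+1\le3\Delta/g$ values. Each value determines $s$ modulo $n/g$, and so arises from at most $g$ pairs $(s,t)$. Thus at most $3\Delta$ pairs of arcs meet, and
\[
|E_m\cap E_n|\le3\big(m\Psi(n)+n\Psi(m)\big)\cdot2\min\Big\{\frac{\Psi(m)}m,\frac{\Psi(n)}n\Big\}\le12\,\Psi(m)\Psi(n)\,.\qedhere
\]
\end{proof}

\subsection{Completing the proof}\label{end}

Fix $M\in\N$, take $N$ large, and let $m$ and $n$ run over $\cN\cap(M,N]$. Apply the Cauchy--Schwarz inequality to the sum of the characteristic functions of the sets $E_n$. By Lemmas~\ref{L3} and~\ref{L4} and the bound $|E_n|\le2\Psi(n)$, we obtain
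$$
\Big|\bigcup_nE_n\Big|\ \ge\ \frac{\big(\sum_n|E_n|\big)^2}{\sum_{m,n}|E_m\cap E_n|}\ \ge\ \frac{\big(S(N)-2S(n_0)-2S(M)\big)^2}{12\,S(N)^2+2S(N)}\,.
$$
By Lemma~\ref{L2}, the right hand side tends to $\frac1{12}$ as $N\to\infty$. Hence, for every $M$, the union of all the sets $E_n$ with $n>M$ has measure at least $\frac1{12}$. As $M\to\infty$ these unions decrease to a subset of $\cW(\psi)$. This proves \eqref{goal}, and Theorem~\ref{T1} follows from Lemma~\ref{L1}.\qed

\section{Proof of Theorem \ref{T2}}

\subsection{Reduction to a divergent sum}

Put $d:=k-1$ and $\Pi(n):=\|n\alpha_1\|\cdots\|n\alpha_d\|$, and let $\cW(\psi)$ now refer to \eqref{ineqk}. Lemma~\ref{L1} holds with the same proof, so again we need only establish \eqref{goal}. If $\psi(n)>\frac12\Pi(n)$ infinitely often, then $\cW(\psi)=\T$. As in \S\ref{setup}, we may therefore assume that every $\alpha_i$ is irrational, that $\psi$ is non-increasing and tends to $0$, and that $\Psi(n):=\psi(n)/\Pi(n)\le\frac12$ for $n\ge n_0$. Let
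$$
\cN:=\Big\{n\in\N:\max_{1\le i\le d}\|n\alpha_i\|\le\Psi(n)\Big\}\,,
$$
and let $r_n\in\Z^d$ be the integer point nearest to $(n\alpha_1,\dots,n\alpha_d)$. Call $s$ admissible for $n$ if $(n,r_n,s)\in\Z^{d+2}$ is primitive, and define $E_n$ and $S(N)$ as before.

If $n\in\cN$ and $p$ divides $n$ and all the coordinates of $r_n$, then $m=n/p$ satisfies $\|m\alpha_i\|=\|n\alpha_i\|/p$ for each $i$. Hence $\Psi(n)\le\Psi(m)/p^d\le\Psi(m)/p$ and $m\in\cN$, and the proof of Lemma~\ref{L3} goes through. So does the proof of Lemma~\ref{L4}, since \eqref{det} holds in each of the $d$ coordinates. In view of \S\ref{end}, it only remains to show that $S(N)\to\infty$.

\subsection{Establishing divergence}

Fix $\theta$ with $\frac1{d+1}<\theta<\frac1d$, and put $\sigma:=\frac1{(d+1)\theta}<1$. Implied constants below depend only on $d$ and $\theta$. Let $N$ be large, and set $a:=(2/N)^{1/d}$ and $b:=N^{-\theta}$, so that $a<b$. The proof of \eqref{pigeon}, with a box in $\T^d$ in place of an arc, shows that for $\delta_1,\dots,\delta_d\in[a,b]$
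$$
\#\{1\le n\le N:\|n\alpha_i\|\le\delta_i\text{ for all }i\}\ >\ N\delta_1\cdots\delta_d-1\ \ge\ \tfrac12N\delta_1\cdots\delta_d\,.
$$
Divide by $(\delta_1\cdots\delta_d)^2$ and integrate over $[a,b]^d$. A given $n$ contributes at most $1/\Pi(n)$ to the left hand side, and contributes nothing unless $\max_i\|n\alpha_i\|\le b$. Hence
\begin{equation}\label{recipk}
\sum_{\substack{1\le n\le N\\ \max_i\|n\alpha_i\|\le N^{-\theta}}}\frac1{\Pi(n)}\ \ge\ \tfrac12N\big(\log(b/a)\big)^d\ \gg\ N(\log N)^d\,.
\end{equation}
Define $N(y)$ as in the proof of Lemma~\ref{L2}. If $N=N(y)>y^{-\sigma}$, then every $n$ occurring in \eqref{recipk} satisfies
$$
\Pi(n)\max_i\|n\alpha_i\|\le N^{-(d+1)\theta}\le y\le\psi(n)\,,
$$
and so lies in $\cN$. It follows that, for all $0<y<1$,
$$
\sum_{n\le N(y)}(\log n)^d\ \ll\ 1+y^{-\sigma}\big(\log(1/y)\big)^d+\sum_{n\in\cN,\ n\le N(y)}\frac1{\Pi(n)}\,,
$$
where the term $1$ accounts for those $y$ for which $N(y)$ is too small for \eqref{recipk} to apply. Since $\sigma<1$, integrating over $y$ gives
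$$
\sum_{n=1}^\infty\min\{1,\psi(n)\}(\log n)^d\ \ll\ 1+\sum_{n\in\cN}\Psi(n)\,.
$$
The left hand side is infinite by \eqref{divk}. Thus $S(N)\to\infty$, and Theorem~\ref{T2} is proved.\qed

\end{document}
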